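\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Forb}{\mathrm{Forb}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{On the number and structure of sparse graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n^{4/3+\eps}\le m\le n^{3/2-\eps}$, we prove that there are $((c+o(1))n^3/m^2)^m$ graphs with $n$ vertices, $m$ edges and no 4-cycle, where $c=0.187\ldots$ is explicit. We also find their typical structure: up to $o(m)$ edges, almost every such graph is a partial lift of a much smaller graph which asymptotically attains the extremal density. We obtain the corresponding sharp count for graphs of girth at least $6$, $8$ and $12$, and we show that the largest $C_4$-free subgraph of $G(n,p)$ has $(0.278\ldots+o(1))p^{1/2}n^{3/2}$ edges for $n^{-1/3+\eps}\le p\le n^{-\eps}$.

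The proofs encode graphs without short even cycles as matchings in a small family of auxiliary graphs, each of which obeys a weighted Moore bound. By a separate argument, we prove the conjecture of Balogh, Bollob\'as and Simonovits on the number of edges of a typical $H$-free graph for every bipartite $H$ which contains a cycle and whose Tur\'an number has the order of a power of $n$.
\end{abstract}

\section{Introduction}
Given a family $\mathcal H$ of graphs, let $\Forb(n,\mathcal H)$ be the set of graphs on $[n]$ with no subgraph in $\mathcal H$. Let $\Forb_m(n,\mathcal H)$ consist of those with exactly $m$ edges, and let $\ex(n,\mathcal H)$ be the largest $m$ for which this set is nonempty. If no member of $\mathcal H$ is bipartite, these sets are well understood even for small $m$. Their typical members were described by \L uczak~\cite{Lu} for triangles, and in general by means of containers~\cite{BMS,ST}. The Tur\'an problem in $G(n,p)$ was solved asymptotically by Conlon and Gowers~\cite{CG} and by Schacht~\cite{Sch}.

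Much less is known when even cycles are forbidden. Kleitman and Winston~\cite{KW} proved that $|\Forb(n,C_4)|=2^{O(n^{3/2})}$. The bound $2^{O(n^{1+1/\ell})}$ was obtained for $\{C_4,C_6,\ldots,C_{2\ell}\}$ by Kohayakawa, Kreuter and Steger~\cite{KKS}, among others, for $C_{2\ell}$ alone by Morris and Saxton~\cite{MS}, and for linear hypergraphs of girth greater than $2\ell$ by Balogh and Li~\cite{BL}. Very recently, Yang~\cite{Y} found the constant in the exponent for $C_4$, proving that $|\Forb(n,C_4)|=2^{(1/2+o(1))n^{3/2}}$.

These totals give little information about graphs with far fewer edges than the maximum. Extending work of F\"uredi~\cite{F} on $C_4$, Morris and Saxton~\cite{MS} showed that
\begin{equation}\label{old}
|\Forb_m(n,C_{2\ell})|\le \left(\frac{Cn^{\ell+1}}{m^\ell}\right)^m
\end{equation}
for some $C=C(\ell)$, once $m$ is slightly larger than $n^{1+1/(2\ell-1)}$. For lower bounds they used the following construction. A \textit{partial lift} of a graph $B$ is obtained by replacing the vertices of $B$ by disjoint sets, called \textit{fibres}, and each edge by a matching, not necessarily perfect, between the corresponding fibres.

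In this paper we show that partial lifts give the true constant in (\ref{old}) for $C_4$, and in its girth version in all cases where the extremal number is asymptotically known from generalized polygons. For $\ell\ge2$, define $\theta=\theta_\ell\in(0,1)$ and $\kappa_\ell$ by
\begin{equation}\label{theta}
1-\theta=e^{-(\ell+1)\theta/2},\qquad \kappa_\ell=e^{\ell}\theta^{\ell-1}(1-\theta)^2 .
\end{equation}
Thus $\kappa_2=0.749\ldots$, $\kappa_3=0.526\ldots$ and $\kappa_5=0.411\ldots$.

\begin{thm}\label{c4}
If $\eps>0$ and $n^{4/3+\eps}\le m\le n^{3/2-\eps}$, then
\[
|\Forb_m(n,C_4)|=\left((\kappa_2+o(1))\frac{n^3}{4m^2}\right)^m .
\]
\end{thm}

\begin{thm}\label{girth}
Let $\ell\ge2$, $\eps>0$ and $n^{1+1/(\ell+1)+\eps}\le m\le n^{1+1/\ell-\eps}$. The number of graphs on $[n]$ with $m$ edges and girth at least $2\ell+2$ is at most
\[
\left((\kappa_\ell+o(1))\frac{n^{\ell+1}}{2(2m)^\ell}\right)^m ,
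\]
with equality for $\ell\in\{2,3,5\}$.
\end{thm}

Our estimates are precise enough to determine what a typical graph looks like.

\begin{thm}\label{structure}
Let $m$ be as in Theorem~\ref{c4}, and put $K=\theta_2^2n^3/(4m^2)$ and $N=n/K$. Almost every graph in $\Forb_m(n,C_4)$ becomes, after $o(n)$ vertices and $o(m)$ edges are deleted, a partial lift with fibres of size $(1+o(1))K$ of a graph with $(1+o(1))N$ vertices, $(1/2+o(1))N^{3/2}$ edges and $o(N^2)$ four-cycles.
\end{thm}

Write $\ex(G,C_4)$ for the largest number of edges in a $C_4$-free subgraph of $G$. In the range below, $\ex(G(n,p),C_4)$ was known to have order $p^{1/2}n^{3/2}$~\cite{F,MS}. We determine it asymptotically.

\begin{thm}\label{random}
Let $\alpha=0.466\ldots$ be the root of $2(1-\alpha)+3\alpha\log\alpha=0$ in $(0,1)$. If $\eps>0$ and $n^{-1/3+\eps}\le p\le n^{-\eps}$, then with high probability
\[
\ex(G(n,p),C_4)=\left(\alpha\sqrt{2(1-\alpha)/3}+o(1)\right)p^{1/2}n^{3/2}.
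\]
\end{thm}

These theorems do not reach $m=\Theta(n^{1+1/\ell})$. In particular, we do not determine the total number of graphs of girth at least $8$. Our last result concerns this top range. Balogh, Bollob\'as and Simonovits~\cite{BBS} conjectured that if $H$ is bipartite and contains a cycle, then almost all $H$-free graphs have between $c\cdot\ex(n,H)$ and $(1-c)\ex(n,H)$ edges, for some $c>0$. Balogh and Samotij proved this for $C_4$~\cite{BS1}, and the upper bound for $K_{2,t}$~\cite{BS2}. We prove it under a growth hypothesis which, by a conjecture of Erd\H os and Simonovits, always holds.

\begin{thm}\label{bbs}
Let $H$ be a bipartite graph containing a cycle, with $\ex(n,H)=\Theta(n^\rho)$ for some $\rho$. Then there is $c>0$ such that almost all graphs in $\Forb(n,H)$ have between $c\cdot\ex(n,H)$ and $(1-c)\ex(n,H)$ edges.
\end{thm}

Our starting point for Theorems~\ref{c4}--\ref{random} is an idea of Yang~\cite{Y}: apply containers only to 4-cycles whose diagonals have small codegree, and express the remaining constraints through matchings in a graph with split vertices. His host graphs have $O(n^{3/2})$ edges. Ours are polynomially denser, and a vertex may have large codegree with polynomially many others. The main new steps are a way of grouping these vertices (Section~\ref{seccert}) and a Moore bound for the resulting structure which is asymptotically exact for every $\ell$ (Section~\ref{secmoore}). The proof of Theorem~\ref{bbs} is independent of these steps.

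All logarithms are natural, $L=\log n$, and $n$ is sufficiently large. A \textit{cherry} is a path with two edges. We write $\Ent$ for entropy, and $\Delta_i(\mathcal H)$ for the largest number of edges of a hypergraph $\mathcal H$ containing a given $i$-set.

\section{Certificates for graphs without short even cycles}\label{seccert}
Fix $\ell\ge2$, $\eps>0$ and $s\in\{1,2\}$. Let $\mathcal F_1=\{C_4,C_6,\ldots,C_{2\ell}\}$ and $\mathcal F_2=\mathcal F_1\cup\{C_{2\ell+1}\}$. In this section and the next, $d$ and $k$ satisfy
\begin{equation}\label{range}
n=kd^\ell,\qquad n^\eps\le k\le n^{-\eps}d .
\end{equation}
Up to constants, they will be the average degree and the size of a fibre. Put $a_j=d^{j/2}k^{j-1}$, so that $a_{j+2}=dk^2a_j$ and $a_ia_j=a_{i+j}/k$.

\subsection{Preliminary results}
We use two container theorems. For the first, see also \cite[Theorem 4.2]{MS}.

\begin{thm}[\cite{ST}]\label{st}
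For every $h\ge2$ there is $\delta>0$ with the following property. Let $0<\tau<1/2$, and let $\mathcal H$ be a nonempty $h$-uniform hypergraph on $N$ vertices with $\Delta_i(\mathcal H)\le\delta\tau^{i-1}e(\mathcal H)/N$ for $2\le i\le h$. Then there are at most $\exp(\tau N\log(1/\tau)/\delta)$ sets, each spanning at most $(1-\delta)e(\mathcal H)$ edges, such that every independent set lies in one of them.
\end{thm}

\begin{thm}[\cite{MS}]\label{ms}
Let $N$ and $q$ be sufficiently large, with $q\le N^{(\ell-1)^2/(\ell(2\ell-1))}/(\log N)^{\ell-1}$. There are $\exp(O(q^{-1/(\ell-1)}N^{1+1/\ell}\log q))$ graphs on $[N]$, each with at most $qN^{1+1/\ell}$ edges, such that every $C_{2\ell}$-free graph on $[N]$ lies in one of them.
\end{thm}

Call a graph on $[n]$ with adjacency matrix $A$ \textit{$(M,i)$-bounded} if all entries of $A^j$ are at most $Ma_j$ for $1\le j\le i$. For $i\ge2$, its degrees are then at most $Mdk$. Splitting a closed walk at a repeated vertex shows that in an $(M,h-2)$-bounded graph,
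\begin{equation}\label{degenerate}
\text{only $O(M^2na_h/k)$ closed walks of length $h$ are not cycles.}
\end{equation}

\begin{lemma}\label{cycles}
Fix $h\ge4$. Let $M$ be a fixed positive power of $L$, and $\eta$ a fixed real power of $L$. Let $\mathcal C$ be a family of $h$-cycles in an $(M,h-2)$-bounded graph $\Gamma$, with each cherry in at most $\eta a_{h-2}$ members. Then there are $e^{O(nd/L)}$ subgraphs of $\Gamma$, each containing $O(\eta M^2L^3na_h)$ members of $\mathcal C$, such that every $C_h$-free subgraph of $\Gamma$ lies in one of them.
\end{lemma}
\begin{proof}
View $\mathcal C$ as a hypergraph on the $N\le Mndk$ edges of $\Gamma$. Put $\tau=1/(kML^3)$ and $D=\eta a_{h-2}/\tau$. We claim that $\Delta_i(\mathcal C)\le\tau^{i-1}D$ for $2\le i\le h$.

For cherries this is the hypothesis. If $i<h$ edges of a cycle form $g$ disjoint paths, then the cycle is completed by $g$ walks of total length $h-i$. The number of completions is
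\[
O(M^ha_{h-i}k^{1-g})=O(M^hd^{1-i/2}k^{1-g})\cdot a_{h-2}k^{2-i}.
\]
Unless $(i,g)=(2,1)$, the first factor is $n^{-\Omega(1)}$, which suffices. For $i=h$ we use $a_{h-2}k^{2-h}\ge d/k\ge n^\eps$.

Thus Theorem~\ref{st} applies to every subgraph containing more than $DN/\delta$ members of $\mathcal C$. After $O(L)$ rounds we have $e^{O(\tau NL^2)}$ subgraphs with $O(DN)$ members each.
\end{proof}

Distinct vertices $x,y$ are \textit{$R$-twins} if $A^{2i}(x,y)\ge a_{2i}/R$ for some $1\le i<\ell$.

\begin{lemma}\label{twins}
If $M,R\ge L$, then a vertex of an $(M,2\ell)$-bounded graph has at most $(MR)^{\ell+2}k$ $R$-twins.
\end{lemma}
\begin{proof}
Write $A^{2i}=P+Q$, where $P$ comes from the eigenvalues $\lambda$ of $A$ with $\lambda^2\le\Lambda:=2MRdk^2$, and $Q$ from the others. Both are positive semidefinite. Since $Q(x,x)\le A^{2i+2}(x,x)/\Lambda\le a_{2i}/(2R)$ for all $x$, every entry of $Q$ is at most $a_{2i}/(2R)$. Also,
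\[
\sum_yP(x,y)^2\le\Lambda^iP(x,x)\le M(2MR)^ika_{2i}^2 .
\]
Hence $A^{2i}(x,y)\ge a_{2i}/R$ for at most $4R^2M(2MR)^ik$ vertices $y$. Now sum over $i$.
\end{proof}

\subsection{Certificate lemma}
\begin{defi}[Frame, split graph, fold]
A \textit{frame} is a graph $\Gamma$ together with a partition of each neighborhood $N(z)$ into \textit{classes at $z$}. Classes at different vertices are regarded as distinct. The \textit{split graph} $F$ has the classes as its vertices. For each edge $zx$ of $\Gamma$, it has an edge joining the class of $x$ at $z$ to the class of $z$ at $x$, and we identify $E(F)$ with $E(\Gamma)$. A walk $x_0x_1\ldots$ has a \textit{fold} at position $i$ if $x_{i-1}$ and $x_{i+1}$ lie in the same class at $x_i$. For closed walks, positions are cyclic.
\end{defi}

The example to keep in mind is the complete blow-up of a graph $B$, with the fibres as classes. There the matchings of $F$ are the partial lifts of $B$, and a fold is a backtracking step in $B$.

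\begin{lemma}[Certificate lemma]\label{cert}
There is $b=b(\ell)\ge2$ such that the following holds for $M=L^b$ and $R=M^C$, where $C\ge2$ is any constant. There is a family of $e^{O(nd/L)}$ \emph{certificates} $(\Gamma,\Gamma_1,\Gamma_2)$, each consisting of a frame and two graphs on $[n]$, such that
\begin{enumerate}[label={\upshape(\roman*)}]
\item $e(\Gamma_1)\le Mndk$ and $e(\Gamma_2)\le ndk/L$;
\item the nonzero degrees of $\Gamma$ lie in $[dk/M,Mdk]$, and its classes have size at most $M^2k$;
\item for $j\le\ell$, $\Gamma$ has at most $Mna_{2j}$ closed walks of length $2j$, of which $O(M^4na_{2j}/R)$ have no fold;
\item if $s=2$, then $\Gamma$ has at most $L^{O(1)}na_{2\ell+1}$ closed walks of length $2\ell+1$.
\end{enumerate}
Moreover, every $G\in\Forb(n,\mathcal F_s)$ has, for some certificate, an edge partition $G_0\cup G_1\cup G_2\cup G_*$ in which $G_*$ is a matching of the split graph of $\Gamma$, and
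\[
e(G_0)\le \frac{2nd}{L^2},\qquad G_1\subseteq\Gamma_1,\qquad e(G_1)\le\frac{e(G)}{(\log L)^2},\qquad G_2\subseteq\Gamma_2 .
\]
\end{lemma}
\begin{proof}
We construct the certificate of $G$ in five steps, each with $e^{O(nd/L)}$ possible outcomes. During the first three we maintain graphs $\Gamma_1,\Gamma_2$ whose union contains $G$.

\medskip\noindent\textbf{Step 1: degrees.}
Let $n/L^{O(1)}\le N\le n$, and take $q=\lceil(N/d^\ell)^{1-1/\ell}L^{2\ell-2}\rceil$ in Theorem~\ref{ms}. This is permitted because (\ref{range}) gives $k\le n^{1/3-\eps/2}$. We obtain $e^{O(Nd/L)}$ containers with at most $N^2dkL^{2\ell}/n$ edges each.

First use $N=n$. Let $W$ consist of the $\lceil n/L^{2\ell+2}\rceil$ vertices of largest degree in the container of $G$, and let $\Gamma_1$ consist of the edges of this container which avoid $W$. Its degrees are at most $L^{O(1)}dk$. The pairs meeting $W$ are covered by at most $n/|W|$ sets of size $N=2|W|$. Choose a container on each of these sets, and let $\Gamma_2$ be their union. It has $O(ndk/L^2)$ edges.

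\medskip\noindent\textbf{Step 2: walks.}
Let $A$ be the adjacency matrix of $\Gamma_1$. As $A^{i+j}(x,y)^2\le A^{2i}(x,x)A^{2j}(y,y)$, boundedness can be checked on the diagonals of even powers. In particular, $\Gamma_1$ is $(L^{O(1)},2)$-bounded.

Suppose that $\Gamma_1$ is $(M',2j-2)$-bounded, where $2\le j\le\ell$ and $M'$ is a power of $L$. Apply Lemma~\ref{cycles} to all its $2j$-cycles, with $\eta=M'$, and replace $\Gamma_1$ by the container of $G\cap\Gamma_1$. By (\ref{degenerate}), $A^{2j}$ now has trace at most $L^{O(1)}na_{2j}$. Move to $\Gamma_2$ all edges at the $\lceil n/(M'L^2)\rceil$ vertices $x$ with largest $A^{2j}(x,x)$. This moves $O(ndk/L^2)$ edges and makes $\Gamma_1$ $(L^{O(1)},2j)$-bounded. After $j=\ell$, it is $(M,2\ell)$-bounded for a suitable $b$. If $s=2$, one more application of Lemma~\ref{cycles} and (\ref{degenerate}) ensures (iv).

\medskip\noindent\textbf{Step 3: cycles without twins.}
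From now on, twins refer to the graph obtained in Step 2. Write $x\approx y$ if $x,y$ are $R$-twins, and call $xzy$ a \textit{twin cherry} if $x\approx y$. For each $2\le j\le\ell$, apply Lemma~\ref{cycles} with $\eta=1/R$ to the $2j$-cycles containing no twin cherry. Afterwards $\Gamma_1$ has $O(M^4na_{2j}/R)$ such cycles. We do not change $\Gamma_1$ again.

\medskip\noindent\textbf{Step 4: seeds.}
Put $Q=(MR)^{\ell+2}$ and $R'=R^6Q^3$. Declare each vertex a \textit{seed} independently with probability $R^2/k$. For every $z$, assign each $x\in N(z)$ to a seed $\sigma\in N(z)$ with $\sigma\approx x$, if one exists. The vertices assigned to $\sigma$ form its \textit{cell at $z$}, which is \textit{small} if it has fewer than $k/R'$ elements. Call a twin cherry $xzy$ \textit{bad} in the following three cases.
\begin{itemize}
\item One of $x,y$ is unassigned at $z$. Since $j(1-R^2/k)^j\le k/R^2$ for all $j$, the expected number of these cherries is at most $Mndk\cdot k/R^2$.
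\item One of $x,y$ lies in a small cell at $z$. In expectation there are at most $MR^2nd$ cells, and hence at most $MR^2nd\cdot(k/R')\cdot Qk$ such cherries.
\item Their seeds $\sigma,\sigma'$ are distinct and are not $R'$-twins. There are at most $n(Qk)^3$ sequences $\sigma\approx x\approx y\approx\sigma'$, and then fewer than $dk/R'$ choices of $z$. So the expected number is at most $(R^2/k)^2n(Qk)^3dk/R'$.
\end{itemize}
All three expectations are $O(Mndk^2/R^2)$. Let $J$ be the graph on the seeds which joins $R'$-twins. By Lemma~\ref{twins} and the inequalities of Markov and Chernoff, we can fix at most $2R^2n/k$ seeds so that $J$ has maximum degree $L^{O(1)}$ and at most $ndk^2/R$ cherries are bad.

Let $r=\lceil(\log L)^4\rceil$. Let $T$ be the set of pairs $xy$ such that $x\approx\sigma$ and $y\approx\sigma'$ for some seeds at distance at most $2r$ in $J$. By (\ref{range}),
\begin{equation}\label{T}
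|T|\le(2R^2n/k)L^{O(r)}(Qk)^2=n^{1+o(1)}k\le nd/L^2 .
\end{equation}

\noindent\textbf{Step 5: classes.}
Fix $z$, and let $J_z$ be the subgraph of $J$ induced by the seeds whose cells at $z$ are not small. As long as the cells of some ball of radius $r$ in $J_z$ have total size more than $M^2k$, call their union a \textit{heavy set at $z$} and delete the ball from $J_z$. Over all $z$ there are at most $nd/M$ heavy sets. At the end, every ball of radius $r$ in $J_z$ has at most $M^2R'$ seeds.

We now use the random partition of Calinescu, Karloff and Rabani~\cite{CKR}. Choose $i\in[r-1]$ and an ordering of $V(J_z)$ uniformly at random. The \textit{centre} of a seed is the first seed within distance $i$ of it. A seed $\sigma$ is \textit{interior} if all its neighbors have the same centre as $\sigma$. Write $B_j$ for the ball of radius $j$ about $\sigma$. Then $\sigma$ is interior whenever the first seed of $B_{i+1}$ lies in $B_{i-1}$. So it fails to be interior with probability at most
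\[
\frac1{r-1}\sum_{i=1}^{r-1}\log\frac{|B_{i+1}|}{|B_{i-1}|}\le\frac{2\log|B_r|}{r-1}=O((\log L)^{-3}).
\]
Do this for every $z$, and call the edges from $z$ to cells of non-interior seeds of $J_z$ \textit{boundary edges}. With probability at least $1/2$, a given graph $G$ has at most $e(G)/(\log L)^2$ boundary edges. By a union bound, there is a list of $n^2$ outcomes which contains a suitable one for every $G$. We choose from this list.

At $z$, merge the cells of interior seeds with a common centre into one class. Make every vertex which is unassigned or lies in a small cell a class by itself. To obtain $\Gamma$ from $\Gamma_1$, delete the boundary edges and the edges from each $z$ to its heavy sets. Then, as long as some vertex has positive degree less than $dk/M$, move its edges to $\Gamma_2$. Restrict the classes to the remaining edges.

\medskip
Properties (i), (ii) and (iv) are now clear. A twin cherry $xzy$ of $\Gamma$ which is not bad has $x,y$ in one class at $z$. Hence a closed walk of length $2j$ without a fold is not a cycle, or is a cycle without twin cherries, or contains a bad cherry. The first two kinds are bounded by (\ref{degenerate}) and Step 3. There are $O((ndk^2/R)Ma_{2j-2})$ walks of the third kind. This proves (iii).

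Finally, each pair in $T$ is joined by at most one cherry of $G$. Put one edge of each such cherry into $G_0$. Any two vertices of a class or of a heavy set form a pair in $T$, so the rest of $G$ has at most one edge from $z$ to each class or heavy set at $z$. Put the edges to heavy sets into $G_0$ as well. By (\ref{T}), $e(G_0)\le2nd/L^2$. Of the remaining edges, put the boundary edges into $G_1$ and the other edges of $\Gamma_2$ into $G_2$. What is left is a matching of the split graph.
\end{proof}

\section{A Moore bound for frames}\label{secmoore}
Let $\Gamma$ be the frame of a certificate, with adjacency matrix $A$ and split graph $F$. In this section the implicit exponents of $M$ and $R$ depend only on $\ell$. We write $\zeta$ for any quantity bounded by $M^{O(1)}R^{-\Omega(1)}$. By choosing $C$ large, we can make $\zeta$ smaller than any fixed power of $1/M$.

\subsection{Walks without folds}
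\begin{lemma}\label{pairs}
Let $2\le j\le\ell$. There are at most $\zeta na_{2j}$ pairs $(W,W')$ of walks of length $j$ with a common first vertex $x$ and a common last vertex such that $W$ has no fold, and the second vertices of $W$ and $W'$ lie in different classes at $x$.
\end{lemma}
\begin{proof}
Let $P_j(x,y)$ count the walks of length $j$ from $x$ to $y$ with no fold. Obtain $P_j^+$ from $P_j$ by keeping only the entries greater than $(Rk)^{j-1}$. Norms and inner products of matrices are entrywise. By (iii), $\|A^j\|_2^2\le Mna_{2j}$. We first show by induction that
\begin{equation}\label{large}
\|P_j^+\|_2^2\le\zeta na_{2j}.
\end{equation}
Clearly $P_1^+=0$. For $j\ge2$, the left side counts pairs of walks without folds between vertices $x,y$ with $P_j^+(x,y)>0$. Each pair forms a closed walk. By (iii) and symmetry, it suffices to count the pairs whose second vertices $v,v'$ lie in one class at $x$.

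The pairs with $P_{j-1}^+(v',y)=0$ number at most
\[
\|P_j^+\|_1\cdot M^2k\cdot(Rk)^{j-2}\le(M^2/R)\|A^j\|_2^2 .
\]
For the others, let $D(v,v')$ be the number of classes containing both $v$ and $v'$. The symmetric matrix $D$ has row sums at most $M^3dk^2$. So these pairs number at most
\[
\langle A^{j-1},DP_{j-1}^+\rangle\le M^3dk^2\|A^{j-1}\|_2\|P_{j-1}^+\|_2\le\zeta na_{2j}.
\]
This proves (\ref{large}).

By (ii), we have $\|A^j-P_j\|_1\le M^{O(1)}n(dk)^j/d$. Therefore
\begin{equation}\label{mixed}
\langle P_j,A^j-P_j\rangle\le(Rk)^{j-1}\|A^j-P_j\|_1+\|P_j^+\|_2\|A^j\|_2\le\zeta na_{2j}.
\end{equation}
Now consider a pair $(W,W')$ as in the statement. If $W'$ has a fold, the pair is counted by (\ref{mixed}). If the closed walk formed by $W$ and $W'$ has no fold, it is counted by (iii). Otherwise this closed walk has exactly one fold, at position $j$. Cutting it at positions $1$ and $j+1$ again gives a pair counted by (\ref{mixed}).
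\end{proof}

\subsection{Construction of the weights}
Put $\beta=(\ell-1)/2$. By Brouwer's fixed point theorem, there are numbers $\xi_u\in(0,1]$, for $u\in V(F)$, such that
\begin{equation}\label{weights}
\xi_u=\max\{1,w_u\}^{-\beta},\quad\text{where}\quad w_u=\sum_{v:\,uv\in E(F)}w_{uv},\quad w_{uv}=\frac{\xi_u\xi_v}k .
\end{equation}
Fix such numbers, and let $\Omega=\sum_uw_u$. Observe that
\begin{equation}\label{identity}
f(\xi_u)=\xi_u^{1/\beta}f(\xi_u)\,w_u\quad\text{for every function $f$ with $f(1)=0$.}
\end{equation}
The next proof adapts the random walk argument of Alon, Hoory and Linial~\cite{AHL}.

\begin{lemma}\label{moore}
If $C=C(\ell)$ is sufficiently large, then $\Omega\le(s^{-1/\ell}+o(1))nd$, uniformly over all certificates.
\end{lemma}
\begin{proof}
We may assume that $\Omega\ge nd/2$. Regard the $w_{uv}$ as weights on the edges of $\Gamma$, and let $\omega(x)$ be the total weight at $x\in[n]$. By (ii), $w_u\le M^2$. Hence the edge weights lie in $[M^{2-2\ell}/k,1/k]$, and the nonzero values of $\omega$ lie in $[M^{1-2\ell}d,Md]$.

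Let $X_0,X_1,\ldots$ be the random walk with these weights, started from the stationary law $\omega/\Omega$. Let $q_j(x,y)$ be its $j$-step transition probabilities. Each starting vertex has probability at most $2M/n$, and each step has probability at most $M^{O(1)}/(dk)$. Let $U$ be the class of $X_1$ at $X_0$, and put
\[
\pi=\frac{\max\{1,w_U\}}{\omega(X_0)}\ge\frac1{Md},\qquad \delta_j=\frac1{M^{2\ell j}d^jk},\qquad
Q_j=\frac{q_j(X_0,X_j)+\delta_j}{\pi\,(q_{j-1}(X_1,X_j)+\delta_{j-1})}.
\]

Fix $2\le j\le\ell$. Write $q_j(X_0,X_j)=S+S'$, where $S=\sum_{x\in U}q_1(X_0,x)q_{j-1}(x,X_j)$. Conditioning on $X_0,X_1$ and summing over $X_j$ gives
\[
\E\,\frac{S}{\pi q_{j-1}(X_1,X_j)}\le\E\,\frac{w_U}{\pi\omega(X_0)}\le1 .
\]
Let $I$ be the indicator that $X_0\ldots X_j$ has no fold, so that $\E I\ge1-M^{O(1)}/d$. By Lemma~\ref{pairs},
\begin{equation}\label{other}
\E[IS']\le M^{O(1)}n^{-1}(dk)^{-2j}\cdot\zeta na_{2j}\le\delta_j
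\end{equation}
when $C$ is large. As $\delta_j=o(\pi\delta_{j-1})$, it follows that $\E[IQ_j]\le1+o(1)$. Since $|\log Q_j|=O(L)$ always, we conclude that $\E\log Q_j\le o(1)$.

Next, $\Ent(X_\ell\mid X_0)\le\log(n/s)+o(1)$. This is trivial for $s=1$. For $s=2$, property (iv) gives
\[
\E\sum_yq_\ell(X_0,y)q_{\ell+1}(X_0,y)\le L^{O(1)}(dk)^{-2\ell-1}a_{2\ell+1}=o(1/n).
\]
By Cauchy--Schwarz, $\E\sum_y\min\{q_\ell(X_0,y),q_{\ell+1}(X_0,y)\}=o(1)$. Thus an independent uniform $\iota\in\{\ell,\ell+1\}$ can be recovered from $(X_0,X_\iota)$ with probability $1-o(1)$. Since $\Ent(X_{\ell+1}\mid X_0)\ge\Ent(X_\ell\mid X_0)$, we get
\[
\log n\ge\Ent(X_\iota\mid X_0)\ge\Ent(X_\ell\mid X_0)+\log2-o(1).
\]

Finally, by stationarity the sum of the $\E\log Q_j$ telescopes. As $\delta_1=o(q_1(X_0,X_1))$,
\[
\sum_{j=2}^\ell\E\log Q_j\ge-\Ent(X_\ell\mid X_0)-\E\log q_1(X_0,X_1)-(\ell-1)\E\log\pi-o(1).
\]
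By reversibility and (\ref{weights}),
\[
\E\log q_1(X_0,X_1)+(\ell-1)\E\log\pi=-\log k-\ell\,\E\log\omega(X_0).
\]
Substituting $\E\log\omega(X_0)=\log\Omega-\Ent(X_0)$ and $n=kd^\ell$, we arrive at
\begin{equation}\label{final}
\ell\log\frac{\Omega}{nd}+\log s+\ell\bigl(\log n-\Ent(X_0)\bigr)\le\sum_{j=2}^\ell\E\log Q_j+o(1)\le o(1).
\end{equation}
The lemma follows, since $\Ent(X_0)\le\log n$.
\end{proof}

From now on $C$ is fixed as in Lemma~\ref{moore}.

\section{Graph enumeration}
\subsection{Counting matchings}
Give each edge $e$ of a graph $F$ an \textit{activity} $t_e>0$, and let $Z(F)$ be the sum of $\prod_{e\in Y}t_e$ over all matchings $Y$. Put $\phi(\xi)=\xi-1-\log\xi$.

\begin{lemma}\label{matchings}
If all activities are at most $t$, then for all positive numbers $\xi_u$,
\[
\log Z(F)\le\sum_{uv\in E(F)}t_{uv}\xi_u\xi_v+\sum_u\phi(\xi_u)+t^2e(F).
\]
\end{lemma}
\begin{proof}
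Choose a matching with probability proportional to its weight. The probability that $u$ is uncovered is $f_u(F)=Z(F-u)/Z(F)$, and $1/f_u(F)=1+\sum_vt_{uv}f_v(F-u)$.

We recall a standard coupling. The random matchings of $F$ and $F-u$ can be coupled so that they agree when $u$ is uncovered, and otherwise their covered sets differ in at most one vertex besides $u$. Indeed, if $u$ is matched to $v$, couple $F-u$ with $F-u-v$ by induction. Since $u$ is covered with probability at most $t\deg u$, the coupling gives
\begin{equation}\label{cavity}
1/f_u(F)\le1+\sum_vt_{uv}f_v(F)+t^2\deg u .
\end{equation}

We prove the lemma by induction on $|V(F)|$. We may assume that $\xi$ minimizes the right side, so that $1/\xi_u=1+\sum_vt_{uv}\xi_v$. Deleting $u$ then decreases the right side by exactly $\log(1/\xi_u)+t^2\deg u$, and it decreases the left side by $\log(1/f_u(F))$. If $f_u(F)\ge\xi_u$ for some $u$, we are done. Otherwise (\ref{cavity}) gives $1/f_u(F)\le(1+t^2\deg u)/\xi_u$ for every $u$, and again we are done.
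\end{proof}

\subsection{Proof of Theorems~\ref{c4} and~\ref{girth}}
Take $\ell=2$ and $s=1$ for Theorem~\ref{c4}, and $s=2$ for Theorem~\ref{girth}. Put $k_0=n^{\ell+1}/(s(2m)^\ell)$. In both cases the claimed value is $((\kappa_\ell+o(1))k_0)^m$.

\medskip\noindent\textbf{Upper bound.}
The function $\xi^{1/\beta}\phi(\xi)$ tends to $0$ at both ends of $(0,1)$, and by (\ref{theta}) its only critical point there is $1-\theta$. Its maximum is $\beta\lambda$, where $\lambda=\theta(1-\theta)^{1/\beta}$. Define $d$ by $2m=\lambda s^{-1/\ell}nd$. Then $k=\lambda^\ell k_0$, condition (\ref{range}) holds, and there are $e^{o(m)}$ certificates.

Fix a certificate, and give every edge activity $t=\lambda/k$. The sums of $t^{e(G_i)}$ over the possible graphs $G_0$, $G_1$ and $G_2$ are at most
\[
n^{O(nd/L^2)},\qquad\sum_{i\le m/(\log L)^2}\frac{(Mnd)^i}{i!}\qquad\text{and}\qquad(1+t)^{ndk/L},
\]
respectively. Each of these is $e^{o(m)}$. Also $t^2e(F)=o(m)$. By Lemma~\ref{matchings}, with the numbers from (\ref{weights}), the certificate accounts for at most
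\begin{equation}\label{one}
t^{-m}\exp\Bigl(\frac{\lambda\Omega}2+\sum_u\phi(\xi_u)+o(m)\Bigr)
\end{equation}
graphs with $m$ edges. By (\ref{identity}), $\sum_u\phi(\xi_u)\le\beta\lambda\Omega$, and by Lemma~\ref{moore}, $\lambda\Omega\le(2+o(1))m$. So (\ref{one}) is at most $((e^\ell+o(1))k/\lambda)^m$. Since $e^\ell k/\lambda=\kappa_\ell k_0$, the upper bound follows.

\medskip\noindent\textbf{Lower bound.}
Let $K=\lfloor\theta^\ell k_0\rfloor$ and $N=\lfloor n/K\rfloor$. There is a graph $B$ on $N$ vertices with $(1/2+o(1))N(N/s)^{1/\ell}$ edges which is $C_4$-free if $s=1$~\cite{Br}, and has girth $2\ell+2$ if $s=2$ and $\ell\in\{2,3,5\}$. In the latter case it is the incidence graph of a generalized polygon of prime order (see~\cite{Be}), padded with isolated vertices. A cycle in a partial lift projects to a closed non-backtracking walk, so partial lifts of $B$ inherit the required property.

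Use fibres of size $K$, and distribute $m$ edges as equally as possible among the edges of $B$. Each matching then has size $j=(\theta+o(1))K$, and it can be chosen in
\[
\binom Kj^2j!=\left((1+o(1))\frac K{e\theta}(1-\theta)^{-2(1-\theta)/\theta}\right)^j=((\kappa_\ell+o(1))k_0)^j
\]
ways, by (\ref{theta}). Multiplying over the edges of $B$ completes the proof.\qed

\subsection{Proof of Theorem~\ref{structure}}
We keep the notation of the upper bound and of Lemma~\ref{moore}, with $\ell=2$ and $s=1$. Put $\xi_*=1-\theta$, so that the number $K$ in the theorem equals $k/\xi_*^4$. By Theorem~\ref{c4}, it suffices to consider certificates for which (\ref{one}) is at least $e^{-o(m)}|\Forb_m(n,C_4)|$. Fix one. All probabilities below refer to the random walk.

By (\ref{identity}), we must have $\Omega=(1+o(1))nd$, and $\xi_U\to\xi_*$ in probability. For a class $u$, let $\mu_u$ be the law of $X_1$ given $U=u$. By (\ref{weights}) and reversibility, with high probability
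\begin{equation}\label{typical}
w_U>1,\qquad w_{X_0X_1}=(1+o(1))\xi_*^2/k,\qquad \mu_U(X_1)=(1+o(1))/K .
\end{equation}
From (\ref{final}) we get $\Ent(X_0)=\log n-o(1)$ and $\E\log Q_2\ge-o(1)$. Together with $\E[IQ_2]\le1+o(1)$, the latter gives $\E[I\phi(Q_2)]=o(1)$. Hence $Q_2\to1$ in probability.

\medskip\noindent\textbf{The fibres.}
Let $\nu$ be the law of $X_1$ given $X_0,X_2$. Since $Q_2\to1$, with high probability $\nu(X_1)=(1+o(1))\mu_U(X_1)$, and by (\ref{other}) also $\nu(U)=1-o(1)$. Given $X_0,U,X_2$, the law of $X_1$ is $\nu$ conditioned on $U$. It follows that $\E\|\nu-\mu_U\|=o(1)$ in total variation.

Reversing the walk gives the same conclusion for the class $U'$ of $X_1$ at $X_2$, and so $\E\|\mu_U-\mu_{U'}\|=o(1)$. Given $X_1$, the classes $U,U'$ are independent and identically distributed. By convexity, the measures $\bar\mu_x=\E[\mu_U\mid X_1=x]$ therefore satisfy $\E\|\mu_U-\bar\mu_{X_1}\|=o(1)$.

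Let $\delta\to0$ sufficiently slowly. The \textit{core} of a class $u$ is the set of $x\in u$ with $\|\mu_u-\bar\mu_x\|\le\delta$ and $|K\mu_u(x)-1|\le\delta$. Call $u$ \textit{good} if its core has $\mu_u$-measure at least $1-\delta$. Then $U$ is good with high probability. If the cores of two good classes meet, their measures are within $2\delta$ of each other, so the cores differ in $O(\delta K)$ vertices.

Take as fibres a maximal family of pairwise disjoint cores of good classes. The core of every good class agrees, up to $O(\delta K)$ vertices, with a unique fibre, which we call its fibre. By Pinsker's inequality $X_0$ is asymptotically uniform, so the fibres cover all but $o(n)$ vertices.

\medskip\noindent\textbf{The base graph.}
Call an edge $zx$ \textit{regular} if its weight is $(1\pm\delta)\xi_*^2/k$, the class of $x$ at $z$ is good, $x$ lies in both the core and the fibre of this class, and the same holds with $z$ and $x$ exchanged. By (\ref{typical}), $X_0X_1$ is regular with high probability.

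Resample $X_1$ within its class at $X_0$ to obtain $X_1'$. Then resample $X_0$ within its class at $X_1'$ to obtain $X_0'$. The edges $X_0X_1$, $X_0X_1'$ and $X_0'X_1'$ have the same law, so with high probability all three are regular. In that case they join the same two fibres, and given $X_0X_1$ each such outcome has probability at most $(1+o(1))/K^2$. Edges inside fibres have total weight $O(n)=o(nd)$. So with high probability $X_0X_1$ joins two distinct fibres which span $(1-o(1))K^2$ regular edges.

Let $B$ be the graph formed by these pairs of fibres, and let $E'$ be the set of regular edges between them. Then $E'$ carries all but $o(nd)$ of the total edge weight $\Omega/2$. Hence
\[
e(B)=(1+o(1))\frac{ndk}{2\xi_*^2K^2}=(1/2+o(1))N^{3/2}.
\]
Two regular edges at a vertex lie in the same class if and only if they lead to the same fibre. Thus $G_*\cap E'$ is a partial lift of $B$. Moreover, each 4-cycle of $B$ gives $(1-o(1))K^4$ closed walks without folds, so by (iii) there are $o(na_4/K^4)=o(N^2)$ such cycles.

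Finally, double the activities outside $E'$. This changes the bound in Lemma~\ref{matchings} by $o(m)$. So the certificate accounts for at most $2^{-\delta' m}e^{o(m)}|\Forb_m(n,C_4)|$ graphs with $|G_*\setminus E'|\ge\delta'm$. Letting $\delta'\to0$ slowly and summing over the certificates completes the proof.\qed

\section{Subgraphs of random graphs}
\subsection{The matching number of a random subgraph}
Let $F_p$ be obtained from $F$ by keeping each edge independently with probability $p$, and let $\mathrm{mat}(F_p)$ be its matching number. Put $\psi(\xi)=1-\xi+\xi\log\xi$. The following bound uses the recursion which underlies the Karp--Sipser formula~\cite{KS,BLS}.

\begin{lemma}\label{ks}
Suppose that $F$ has maximum degree at most $\Lambda/p$, where $\Lambda\ge2$. For every integer $r\ge2$ and all $\xi_u\in[0,1]$,
\[
(1-1/r)\,\E\,\mathrm{mat}(F_p)\le p\sum_{uv\in E(F)}\xi_u\xi_v+\sum_u\psi(\xi_u)+\Lambda^{O(r)}p^2e(F).
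\]
\end{lemma}
\begin{proof}
We may assume that $\xi$ minimizes the right side. Then $\xi_u=\exp(-p\sum_{v\in N_F(u)}\xi_v)$, and the first two terms add up to $\sum_u(1-\xi_u+\frac12\xi_u\log\xi_u)$.

On the directed edges of $F_p$ define
\[
m^0_{vu}=\xi_v,\qquad m^{i+1}_{vu}=\prod_{x\in N_{F_p}(v)\setminus\{u\}}(1-m^i_{xv}).
\]
Let $Y_u^i$ be a sum of independent Bernoulli variables with means $m^i_{vu}$, for $v\in N_{F_p}(u)$, and put $c^i_u=\frac12\E[\min\{2,Y^i_u\}\mid F_p]$. For an edge $uv$ of $F_p$, separating the variable of $v$ from the others gives $2c_u^i\ge m^i_{vu}+1-m^{i+1}_{uv}$. Add the inequality with $u,v$ exchanged, and sum over $0\le i<r$. The sum telescopes to give $\sum_i(c_u^i+c_v^i)\ge r-1$. Consequently
\[
(r-1)\,\mathrm{mat}(F_p)\le\sum_{i<r}\sum_uc_u^i .
\]

Consider the branching process with root of type $u$, in which a vertex of type $v$ has, independently, a Poisson number with mean $p$ of children of each type in $N_F(v)$. Make the same definitions on this tree. By induction on $i$, the value $m^i$ sent to its parent by a vertex of type $v$ has mean $\xi_v$. So $Y_u^i$ is Poisson with mean $-\log\xi_u$, and $\E c_u^i=1-\xi_u+\frac12\xi_u\log\xi_u$.

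Couple the first $r+1$ generations with the exploration of $F_p$ from $u$. The coupling fails only if a type is repeated, or if a Poisson variable differs from the corresponding Bernoulli variable, which has probability at most $p^2$ each time. The expected numbers of non-root vertices and of pairs of vertices are at most $\Lambda^{O(r)}p\deg u$. So the failure probability is at most $\Lambda^{O(r)}p^2\deg u$. Since $0\le c_u^i\le1$, summing over $u$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{random}}
The maximum of $\xi^2\psi(\xi)$ on $[0,1]$ is attained at $\alpha$ and equals $\lambda/2$, where now $\lambda=2\alpha^2(1-\alpha)/3$. Apply Lemma~\ref{cert} with $\ell=2$, $s=1$ and $k=\lambda/p$. Condition (\ref{range}) holds with $\eps/2$ in place of $\eps$. For every certificate, Lemma~\ref{ks} with $r$ an arbitrarily large constant, (\ref{identity}) and Lemma~\ref{moore} give
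\[
\E\,\mathrm{mat}(F_p)\le\lambda\Omega+o(nd)\le(\lambda+o(1))nd=(\sqrt\lambda+o(1))p^{1/2}n^{3/2}.
\]
Also, $G(n,p)$ contains $o(nd)$ edges of $\Gamma_2$ in expectation. Both random variables are self-bounding, so each satisfies $\Pr(Y\ge\E Y+x)\le\exp(-x^2/(2\E Y+x))$; see~\cite{BLM}. There are $e^{o(nd)}$ certificates, so with high probability none of these variables exceeds its mean by more than $o(nd)$. The partition in Lemma~\ref{cert} then gives the upper bound for all $C_4$-free subgraphs of $G(n,p)$.

For the lower bound, let $\gamma=-(\log\alpha)/\alpha=2(1-\alpha)/(3\alpha^2)$ and $K=\lfloor\gamma/p\rfloor$. Since $\gamma<e$ and $\alpha=e^{-\gamma\alpha}$, the Karp--Sipser formula~\cite{KS,BLS} says that the expected matching number of $(K_{K,K})_p$ is
\[
(2-2\alpha-\gamma\alpha^2+o(1))K=\left(\tfrac43(1-\alpha)+o(1)\right)K.
\]
Take an extremal $C_4$-free graph on $\lfloor n/K\rfloor$ vertices, with fibres of size $K$. Over each of its edges, choose a maximum matching of $G(n,p)$. The sizes of these matchings are independent, so with high probability the resulting partial lift has $(\sqrt\lambda+o(1))p^{1/2}n^{3/2}$ edges.\qed

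\section{The number of edges of a typical $H$-free graph}
\subsection{Independent sets of nearly maximum size}
\begin{lemma}\label{ratio}
Consider a hypergraph on $N$ vertices with edges of size at most $h$ and independence number $a$. If $n_j$ is its number of independent $j$-sets, then
\[
\frac{n_{j+1}}{n_j}\le\frac{hN(a-j)}{(j+1)^2}\qquad\text{for }0\le j\le a.
\]
\end{lemma}
\begin{proof}
For an independent set $I$, let $D(I)$ be the set of $y\notin I$ for which $I+y$ is independent. The mean of $|D(I)|$ over independent $j$-sets is $r_j=(j+1)n_{j+1}/n_j$.

For $j\ge1$, choose an independent $j$-set $I$ and $x\in I$ uniformly. Then $I-x$ takes each value $I'$ with probability proportional to $|D(I')|$, so $\E|D(I-x)|\ge r_{j-1}$ by Cauchy--Schwarz. If $y\in D(I-x)\setminus D(I)$, then either $x=y$, or $I+y$ contains an edge and every such edge contains $x$. So each $y$ arises from at most $h$ choices of $x$, and $r_{j-1}\le r_j+hN/j$. As $r_a=0$, summing gives $r_j\le hN(a-j)/(j+1)$.
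\end{proof}

\begin{thm}\label{abstract}
Suppose that a hypergraph with edges of size at most $h$ and independence number $a$ has at most $2^{Ca}$ independent sets. Put $c=2^{-4C}/(16h)$. Then the proportion of independent sets of size at least $(1-c)a$ is at most $2^{2-ca}$.
\end{thm}
\begin{proof}
We partition the independent sets into \textit{pieces} of the form $\{I:S\subseteq I\subseteq S\cup V\}$, where $S\cap V=\emptyset$. Initially $S=\emptyset$ and $V$ is the whole vertex set. If some $v\in V$ lies in a proportion at most $2^{-4C}$ of a piece, split the piece according to whether $v\in I$, discarding empty parts.

Each vertex added to $S$ shrinks the piece by a factor of at least $2^{4C}$, so $|S|\le a/4$. When no split is possible, double counting gives $|V|\le2^{4C}a$. The sets $I\setminus S$ of a piece are the independent sets of a hypergraph on $V$ with edges of size at most $h$ and independence number at most $a-|S|$. If $|S|+j\ge(1-2c)a$, then $j\ge a/2$, and Lemma~\ref{ratio} gives $n_{j+1}\le8ch2^{4C}n_j=n_j/2$. So the required bound holds within every piece.
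\end{proof}

Theorem~\ref{abstract} applies to any forbidden subgraph problem with a counting bound of the form $2^{O(\ex)}$. For example, by~\cite{BL} and the construction in~\cite{LV}, almost all linear $3$-graphs without a linear 4-cycle have at most $1-c$ times the maximum possible number of edges, for some $c>0$.

\subsection{Proof of Theorem~\ref{bbs}}
We may assume that $H$ has no isolated vertices. Let it have $v$ vertices and $h$ edges, and let $m_2$ be the maximum of $(e(H')-1)/(v(H')-2)$ over its subgraphs $H'$ with at least three vertices. Since $H$ is bipartite, $\rho<2$. Since $H$ contains a cycle, $\ex(n,H)/n^{2-1/m_2}\to\infty$ by~\cite{BK}, and so $\rho>2-1/m_2$.

We claim that for some constant $K_0$, there are at most $2^{\ex(n,H)/4}$ graphs with at most $K_0n^\rho$ edges each, such that every $H$-free graph lies in one of them. This is due in substance to Ferber, McKinley and Samotij~\cite{FMS}, whose argument we include.

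Fix $A\ge1$ with $\ex(N,H)\le AN^\rho$ for all $N$. Let $\Gamma$ have $Kn^\rho$ edges, where $K\ge K_0$, and put $q=(4A/K)^{1/(2-\rho)}$, so that $1/n\le q<1$. Take a maximal family $\mathcal C$ of copies of $H$ in $\Gamma$ such that each nonempty edge set $Y$ lies in at most $\lceil q^{v(Y)-v}\rceil$ members. Call $Y$ \textit{saturated} if equality holds. By maximality, every copy of $H$ in $\Gamma$ contains a saturated set.

Keep each vertex with probability $q$, and delete an edge from each surviving saturated set. The result is $H$-free. Taking expectations gives
\[
q^2e(\Gamma)-2^hq^v|\mathcal C|\le2A(qn)^\rho=q^2e(\Gamma)/2 .
\]
Thus $|\mathcal C|\ge2^{-h-1}q^{2-v}e(\Gamma)$, while $\Delta_i(\mathcal C)\le2q^{2-v+(i-1)/m_2}$ for $1\le i\le h$. So Theorem~\ref{st} applies with $\tau=O(q^{1/m_2})$. It gives $\exp(O(K^{-\gamma}n^\rho))$ containers for some fixed $\gamma>0$, because $m_2(2-\rho)<1$. By the bound on $\Delta_1$, each omits a fixed positive proportion of $E(\Gamma)$. Iterating from $K_n$ gives $\exp(O(K_0^{-\gamma}n^\rho))$ containers in all, which proves the claim for large $K_0$.

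By the claim, $|\Forb(n,H)|=2^{O(\ex(n,H))}$. The upper bound on the number of edges now follows from Theorem~\ref{abstract}, applied to the hypergraph of copies of $H$ in $K_n$. For the lower bound, if $c$ is sufficiently small, the number of $H$-free graphs with at most $c\cdot\ex(n,H)$ edges is at most
\[
2^{\ex(n,H)/4}\sum_{i\le c\cdot\ex(n,H)}\binom{\lceil K_0n^\rho\rceil}i\le2^{\ex(n,H)/2}.
\]
Since $|\Forb(n,H)|\ge2^{\ex(n,H)}$, the theorem follows.\qed

\end{document}
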